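\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Polyominoes, Spread Decompositions, and Uniform Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that polyominoes with $n$ cells can be generated exactly uniformly at
random in expected polynomial time, and counted to within a factor $1\pm\eps$ in
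randomized time polynomial in $n$ and $1/\eps$. The same holds for site animals,
bond animals, and trees in every periodic lattice of every dimension, up to
translation or up to symmetry, and for self-avoiding polygons of given area. As a
consequence, Klarner's constant can be approximated to within $\eps$ in randomized
time polynomial in $1/\eps$.

These results come from a general theorem on recursive decompositions whose parts
are allowed to interact. It replaces equations for generating functions by a
single inequality, which in our applications follows from concatenation. The
theorem also applies to unlabeled graphs of bounded rank-width.
\end{abstract}

\maketitle

\section{Introduction}

Many algorithms for drawing a combinatorial structure uniformly at random start
from a recursive decomposition. One distinguishes a part of the structure, removes
it, and is left with smaller structures that can be chosen independently. The
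recursive method~\cite{NW,FZV} and Boltzmann samplers~\cite{DFLS} turn such a
description into a generator, with branching probabilities read off from
generating functions. For unlabeled structures, the cycle-pointing operator of
Bodirsky, Fusy, Kang, and Vigerske~\cite{BFKV} supplies the distinguished part
without introducing a bias, and P\'olya theory accounts for the symmetries. This
gives very fast samplers for trees and tree-like graphs. The reach of these methods
ends where the parts cease to be independent, because there are then no equations
to work from.

The classical example on the other side of this boundary is the \emph{cell growth
problem}, which appears in Harary's list of unsolved enumeration
problems~\cite{Harary}; see also~\cite{HP}. It asks for the number $t_n$ of
\emph{polyominoes}, that is, connected sets of $n$ cells of the square grid, up to
translation or up to congruence. The analogous objects in other lattices are called
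\emph{lattice animals}. Together with lattice trees, they are the standard model of
branched polymers. A polyomino is easy to cut into two smaller ones, but two
polyominoes that are put together will in general collide. No formula for $t_n$ is
known, and the known methods for computing it exactly, such as~\cite{Jensen}, take
superpolynomial time. Klarner~\cite{Klarner} proved that
$\lambda=\lim t_n^{1/n}$ exists. This constant is believed to be close to $4.0626$,
whereas extensive computations gave only the bounds
$4.0025\le\lambda\le4.5252$~\cite{BRS,BS}.

Random animals have been simulated with Markov chains~\cite{JM} and with population
methods~\cite{HNG}, without polynomial guarantees. The sampler of Blanca, Cannon,
and Perkins~\cite{BCP} is rigorous, but it works at a subcritical weight per cell
and therefore produces small animals. Cutting an animal into two large parts
underlies the bounds $t_n\ge\lambda^n n^{-O(\log n)}$ of Janse van
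Rensburg~\cite{JvR} for trees and of Bui~\cite{Bui} for polyominoes. A recursive
rejection sampler based on such cuts loses a polynomial factor at each of $\log n$
levels. For self-avoiding walks, Randall and Sinclair~\cite{RS} gave algorithms
that run in polynomial time under an unproved conjecture. To our knowledge, no
polynomial-time algorithm was known for approximately counting or sampling
polyominoes.

In this paper we give such algorithms, unconditionally. In every periodic lattice
we count site animals, bond animals, and trees of size $n$ to within a factor
$1\pm\eps$, in time polynomial in $n$ and $1/\eps$ (Theorem~\ref{thm:animals}). We
approximate their growth constants in time polynomial in $1/\eps$
(Theorem~\ref{thm:growth}). We also sample them \emph{exactly} uniformly in expected
polynomial time (Theorem~\ref{thm:final}). The results hold with or without
symmetries factored out, and they also hold for polyominoes without holes.

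To see how the method works, suppose that we keep a \emph{population} of
polynomially many random polyominoes of each size. A population of larger ones is
obtained by trying to join all pairs of smaller ones, discarding collisions, and
thinning out the survivors. The danger is that a few small polyominoes fit so well
into larger ones that their descendants take over. We show that this cannot happen.
If we remove $k$ prescribed branches from a polyomino, what remains is again a
polyomino, with $k$ marked cells. The inequality $t_it_j\le t_{i+j}$ then shows that
the prescribed branches are at most $n^{O(k)}$ times more likely to occur than if
they were independent and uniform. We call a decomposition with this property
\emph{spread}. Polynomial populations suffice for every spread decomposition
(Theorems~\ref{thm:count} and~\ref{thm:sample}), and no information about the
asymptotic form of the counting sequence is needed.

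Population algorithms have a long history; see~\cite{AV}, and~\cite{DC} for a
divide-and-conquer version. Closest to our work are the approximation schemes for
tree automata and context-free languages~\cite{GJKSM,ACJR,MC}. In particular, we
take from Meel and de Colnet~\cite{MC} the thinned populations and the idea of
organizing the second moment by the maximal common subtrees of two derivations. In
their setting the necessary inequality holds because any word can be substituted
into a derivation. This is false for animals. Our contribution is to isolate the
inequality and to prove it without substitution. For random generation we also use
the conditional resampling of~\cite{ADH,ALV}, and the removal of an exponentially
small error by brute force, as in~\cite{GLMP}.

The same theorems apply to unlabeled graphs. They cover every hereditary, addable
class of bounded rank-width that can be recognized in polynomial time
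(Theorem~\ref{thm:graphs}). Neither cycle index sums nor a unique decomposition
theorem for the class is required. The price of this generality is speed. Our
polynomials have large degree, we do not obtain new digits of $\lambda$, and for the
classes treated in~\cite{BFKV} the samplers given there are much faster.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} fixes the terminology. In Section~\ref{sec:spread} we
define spread decompositions and prove the basic estimate on populations.
Section~\ref{sec:enum} derives the approximation scheme and applies it to lattice
trees, animals, graphs, and growth constants. Section~\ref{sec:gen} is devoted to
exactly uniform random generation.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. Randomized algorithms use fair random bits, and
running times are measured in bit operations. A lattice or a class of graphs is
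always fixed, and polynomials may depend on it.

\subsection{Classes and pointings}
A \emph{class} is a disjoint union $\cA=\bigcup_{n\ge1}\cA_n$ of finite nonempty
sets. An \emph{object} $\alpha\in\cA_n$ has \emph{size} $|\alpha|=n$, and we put
$a_n=|\cA_n|$. Each object is coded by a unique string of length polynomial in its
size. For unlabeled structures this means that we work with canonical forms.

An \emph{approximation scheme} for $\cA$ is a randomized algorithm that, given $n$,
$\eps$, and $\delta$, returns with probability at least $1-\delta$ a number within
$\eps a_n$ of $a_n$. It must run in time polynomial in $n$, $1/\eps$, and
$\log(1/\delta)$. An \emph{exact sampler} returns a uniformly distributed element of
$\cA_n$ in expected time polynomial in $n$.

\begin{definition}
A class $\cA$ is a \emph{pointing} of a class $\cB$ if, for each $n$, there is a
partial map $\varphi$ from $\cA_n$ onto $\cB_n$ such that
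\begin{itemize}
\item the domain of $\varphi$, the value $\varphi(\alpha)$, and the cardinality of
the fiber containing $\alpha$ are computable in polynomial time;
\item $a_n\le P(n)b_n$ for a polynomial $P$, where $b_n=|\cB_n|$.
\end{itemize}
We let $f(\alpha)$ be the reciprocal of the cardinality of the fiber containing
$\alpha$, and put $f(\alpha)=0$ outside the domain of $\varphi$.
\end{definition}

Thus $b_n=\sum_{\alpha\in\cA_n}f(\alpha)$. In the cycle pointing of~\cite{BFKV} all
fibers have cardinality $n$. We allow a bias, as long as it can be corrected.

\subsection{Decompositions}
\begin{definition}
A \emph{decomposition} of $\cA$ assigns to every object $\alpha$ of size at least
$2$ a pair of objects $(\alpha',\alpha'')$, its \emph{split}, with
$|\alpha'|+|\alpha''|=|\alpha|$. We require that in polynomial time one can
\begin{itemize}
\item compute the split of a given object;
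\item list all objects whose split is a given pair $(\beta,\gamma)$;
\item produce one object of a given size.
\end{itemize}
\end{definition}

The list in the second item may be empty, and it may depend on $\beta$ and $\gamma$
in an arbitrary way. This is the difference from a recursive specification.

A \emph{placed object} is a pair $u=(I,\beta)$, where $I$ is an interval of integers
and $|\beta|=|I|$. We write $|u|=|I|$. If $|u|\ge2$, the \emph{children} of $u$ are
$(I',\beta')$ and $(I'',\beta'')$, where $I'$ consists of the first $|\beta'|$
elements of $I$ and $I''=I\setminus I'$. The \emph{constituents} of $u$ are $u$ and
all its descendants. They form a set $D(u)$ of $2|u|-1$ placed objects. An object
$\alpha\in\cA_m$ is identified with the placed object $([m],\alpha)$.

\subsection{Lattices and animals}
A \emph{lattice} is a connected, locally finite graph $\LL$ on a vertex set
$\ZZ^d\times[s]$, with $d\ge1$, whose edges are invariant under the translations of
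$\ZZ^d$. Examples are the hypercubic, triangular, honeycomb, and diamond lattices.
We write $\Delta$ for the maximum degree.

A \emph{site animal} is a finite connected set of vertices, and a \emph{lattice
tree} is a finite subgraph that is a tree. Their size is the number of vertices. A
\emph{bond animal} is a finite connected subgraph with at least one edge, and its
size is the number of edges. Polyominoes are the site animals of the square lattice
$\ZZ^2$. A polyomino is \emph{hole-free} if its complement in $\ZZ^2$ is connected.
The boundaries of hole-free polyominoes are the self-avoiding polygons, so here the
size is the enclosed area.

\emph{Fixed} structures are considered up to translation. \emph{Free} structures are
considered up to a given group of automorphisms of $\LL$ that contains the
translations as a normal subgroup of finite index.

\section{Spread Decompositions}\label{sec:spread}

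\subsection{The spread condition}
\begin{definition}
A decomposition of $\cA$ is \emph{spread} if there is a nondecreasing polynomial
$L\ge1$ with the following property. For all $m$, and all placed objects
$u_1,\dots,u_k$ on pairwise disjoint intervals of $[m]$,
\begin{equation}\label{eq:spread}
\bigl|\{\alpha\in\cA_m : u_1,\dots,u_k\in D(\alpha)\}\bigr|
\;\le\; L(m)^k\,\frac{a_m}{a_{|u_1|}\cdots a_{|u_k|}} .
\end{equation}
A class is \emph{spread-decomposable} if it has a pointing with a spread
decomposition.
\end{definition}

After division by $a_m$, the inequality compares the constituents of a uniform
object with independent uniform objects. It is only an upper bound, so most
combinations of constituents are allowed to be impossible.

\subsection{Populations}\label{sec:pop}
Consider a class $\cA$ with a spread decomposition. Fix $n\ge2$ and
$0<\eps\le1/4$, and put
\[
L=L(n),\qquad N=\lceil 32nL^2/\eps^2\rceil .
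\]
Let $M$ be the least power of two with $M\ge48n^2N$.

It is convenient to have many objects of every size. We therefore replace each
object $\alpha$ by all pairs $(\alpha,c)$, where $c$ is a word of length $|\alpha|$
over $6N$ letters, and we split $c$ after its first $|\alpha'|$ letters. This
multiplies $a_m$ by $(6N)^m$, and it multiplies both sides of~\eqref{eq:spread} by
the same power of $6N$. Counting and sampling for the two classes are equivalent.
Whenever we work with populations we assume that this has been done, so that
\[
6N\le a_m\le 2^B\qquad(1\le m\le n)
\]
for a known integer $B$ that is polynomial in $n$ and $\log(1/\eps)$.

The populations depend on \emph{rates} $p_1,p_2,\dots$, which are powers of two. The
rate $p_m$ is \emph{good} if
\[
N\le p_ma_m\le6N .
\]
Good rates are at most $1$. We define
\[
\theta(\beta)=p_1\ \text{ if }|\beta|=1,\qquad
\theta(\beta)=\frac{p_{|\beta|}}{p_{|\beta'|}\,p_{|\beta''|}}\ \text{ otherwise}.
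\]
Every placed object $(I,\beta)$ with $I\subseteq[n]$ receives an independent
\emph{coin}, which succeeds with probability $\min(1,\theta(\beta))$. The
\emph{population} $S_I$ is the set of objects $\beta$ of size $|I|$ for which all
coins in $D(I,\beta)$ succeed. An \emph{overflow} is the event that one of the
populations under consideration has more than $M$ elements.

There are exponentially many coins, but few of them have to be tossed. The procedure
in Figure~\ref{fig:pop} computes the populations, or detects an overflow, in
polynomial time. Since the split of an object is unique, it tosses each coin at most
once.

\begin{figure}[ht]
\begin{tabular}{|l|}
\hline\\[-.25cm]
{\bf for each} interval $I$, in order of increasing length, {\bf do}\\
\hspace{.6cm}{\bf if} $|I|=1$ {\bf then} $C_I\leftarrow\cA_1$\\
\hspace{.6cm}{\bf else} $C_I\leftarrow$ all objects whose split lies in
$S_{I'}\times S_{I''}$,\\
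\hspace{2.4cm}for a cut of $I$ into a left interval $I'$ and a right interval $I''$;\\
\hspace{.6cm}$S_I\leftarrow$ those $\beta\in C_I$ for which the coin of $(I,\beta)$
succeeds;\\
\hspace{.6cm}{\bf if} $|S_I|>M$ {\bf then} stop and report an overflow\\
{\bf end for}\\[.1cm]
\hline
\end{tabular}
\caption{Computing the populations $S_I$ from the lists of candidates $C_I$.}
\label{fig:pop}
\end{figure}

\subsection{Common constituents}
A set $F$ of placed objects on intervals of $[n]$ is \emph{closed} if it contains
the children of each of its members. For a placed object $u$, the set $D(u)\cap F$
is then the disjoint union of the sets $D(v)$, where $v$ runs over the maximal
elements of $D(u)\cap F$. These elements lie on disjoint intervals. We denote their
set by $\tau_F(u)$ and put
\[
w_F(u)=\prod_{v\in\tau_F(u)}\frac1{p_{|v|}} .
\]

\begin{lemma}[overlap estimate]\label{lem:overlap}
Suppose that $p_1,\dots,p_m$ are good, and let $F$ be a closed set whose members
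have size at most $m$.
\begin{enumerate}
\item If $|u|\le m$, all coins in $D(u)$ succeed with probability $p_{|u|}$.
\item For every placed object $u$, all coins in $D(u)\cap F$ succeed with
probability $1/w_F(u)$.
\item For every interval $I\subseteq[n]$,
\[
\sum_{\beta\in\cA_{|I|}}w_F(I,\beta)\le a_{|I|}\Bigl(1+\frac LN\Bigr)^{|F|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta$ be an object of size at most $m$ whose split has sizes $i$ and $j$.
Applying~\eqref{eq:spread} to its two children gives $a_ia_j\le L^2a_{i+j}$. Hence
\[
\theta(\beta)\le\frac{6N}{a_{i+j}}\cdot\frac{a_ia_j}{N^2}\le\frac{6L^2}{N}\le1 .
\]
Thus the coin of $\beta$ succeeds with probability exactly $\theta(\beta)$, and the
same is true for objects of size $1$. The product of $\theta$ over $D(u)$ telescopes
to $p_{|u|}$. This proves (1), and (2) follows by independence.

For (3), we group the objects $\beta$ according to the set
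$\tau=\tau_F(I,\beta)\subseteq F$. By~\eqref{eq:spread}, shifted to the interval
$I$, a given set $\tau$ arises for at most
$L^{|\tau|}a_{|I|}/\prod_{v\in\tau}a_{|v|}$ objects. This is also true when $\tau$
is empty. The sum is therefore at most
\[
a_{|I|}\sum_{\tau\subseteq F}\ \prod_{v\in\tau}\frac{L}{p_{|v|}a_{|v|}}
\;\le\;a_{|I|}\sum_{\tau\subseteq F}\Bigl(\frac LN\Bigr)^{|\tau|}
\;=\;a_{|I|}\Bigl(1+\frac LN\Bigr)^{|F|}.\qedhere
\]
\end{proof}

The sets $F$ that we use have at most $4n$ elements. Each of them costs a factor
$1+L/N$, rather than a constant or polynomial factor. This is why the depth of the
decomposition plays no role.

\section{Application to Enumeration}\label{sec:enum}

We first show that the spread condition suffices for approximate counting. We then
verify it for structures in lattices and for graphs.

\subsection{The approximation scheme}\label{sec:scheme}
We keep the notation of Section~\ref{sec:pop}. Let $2\le m\le n$, and let
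$h:\cA_m\to[0,1]$ be computable in polynomial time. Given $p_1,\dots,p_{m-1}$, a
\emph{trial} computes the populations on the proper subintervals of $[m]$, and then
the list $C_{[m]}$. It returns
\[
Y=\sum_{\alpha\in C_{[m]}}\frac{h(\alpha)}{p_{|\alpha'|}\,p_{|\alpha''|}},
\]
unless there is an overflow, in which case it returns $0$.

\begin{lemma}\label{lem:trial}
If $p_1,\dots,p_{m-1}$ are good, then with probability at least $3/4$ a trial
returns a number within $\eps a_m$ of $\sum_{\alpha\in\cA_m}h(\alpha)$.
\end{lemma}

\begin{proof}
We regard $Y$ as a function of all the coins, defined also in case of overflow. Put
$F_\alpha=D(\alpha)\setminus\{\alpha\}$ and $q_\alpha=p_{|\alpha'|}p_{|\alpha''|}$.
We have $\alpha\in C_{[m]}$ if and only if all coins in $F_\alpha$ succeed. By
Lemma~\ref{lem:overlap} this has probability $q_\alpha$, so
$\EE Y=\sum_\alpha h(\alpha)$. Since $F_\alpha\cap F_\beta=D(\beta)\cap F_\alpha$,
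the same lemma gives
\[
\PP(\alpha,\beta\in C_{[m]})=q_\alpha q_\beta\,w_{F_\alpha}(\beta).
\]
Using $w_{F_\alpha}\ge1$ and $|F_\alpha|\le2n$, we obtain
\[
\operatorname{Var}Y
=\sum_{\alpha,\beta}h(\alpha)h(\beta)\bigl(w_{F_\alpha}(\beta)-1\bigr)
\le a_m^2\Bigl(\bigl(1+\tfrac LN\bigr)^{2n}-1\Bigr)
\le\frac{4nL}{N}\,a_m^2\le\frac{\eps^2a_m^2}{8}.
\]
By Chebyshev's inequality, $|Y-\EE Y|>\eps a_m$ has probability at most $1/8$. There
are at most $n^2$ populations, each of expected cardinality at most $6N$. By
Markov's inequality, an overflow has probability at most $6n^2N/M\le1/8$.
\end{proof}

The rates are found one after the other by the following \emph{calibration}, which
has an odd integer $K$ as parameter. Put $\hat a_1=a_1$. For $m\ge2$, let $\hat a_m$
be the median of $K$ independent trials with $h=1$, replaced by the nearest point of
$[1,2^B]$ if necessary. In both cases let $p_m$ be the power of two with
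\[
2N\le p_m\hat a_m<4N .
\]
If $|\hat a_m-a_m|\le a_m/4$, then $p_m$ is good. By Lemma~\ref{lem:trial} and
Hoeffding's inequality,
\begin{equation}\label{eq:calib}
\PP(p_1,\dots,p_n\text{ are all good})\ge1-ne^{-K/8}.
\end{equation}
Whether or not the rates are good, a trial takes time polynomial in $n$ and
$1/\eps$.

\begin{theorem}[approximate counting]\label{thm:count}
Every spread-decomposable class has an approximation scheme.
\end{theorem}

\begin{proof}
Let $\cA$ be a pointing of $\cB$ with a spread decomposition, and let $\eps_0$ be the
required relative error. Take $\eps=\min(1/4,\eps_0/P(n))$. Calibrate the rates, and
return the median of $K$ trials with $m=n$ and $h=f$. With probability at least
$1-(n+1)e^{-K/8}$, the result is within $\eps a_n\le\eps_0b_n$ of
$\sum_\alpha f(\alpha)=b_n$. So $K=O(\log(n/\delta))$ suffices. The factor $(6N)^n$
introduced in Section~\ref{sec:pop} is divided out at the end.
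\end{proof}

\subsection{Trees}\label{sec:trees}
Let $\LL$ be a lattice. We fix a total order on its edges that is invariant under
translations: we order the finitely many orbits of edges, and within an orbit we use
the lexicographic order of $\ZZ^d$.

\begin{definition}
Let $\cT$ be a translation-invariant family of lattice trees, and let $t_m$ be the
number of its fixed trees with $m$ vertices. We call $\cT$ \emph{admissible} if the
following conditions hold.
\begin{enumerate}
\item Membership in $\cT$ can be decided, and a member of any given size can be
produced, in polynomial time.
\item Every subtree of a member of $\cT$ is in $\cT$.
\item There is a constant $c$ such that $t_it_j\le(i+j)^c\,t_{i+j}$ for all
$i,j\ge1$.
\end{enumerate}
\end{definition}

By deleting a leaf, we see that condition (2) implies
\begin{equation}\label{eq:leaf}
t_{m+1}\le\Delta m\,t_m .
\end{equation}

\begin{proposition}[decomposing lattice trees]\label{prop:trees}
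Let $\cT$ be admissible, and let $\cA$ be the class of its trees with a root vertex,
up to translation. Then $\cA$ has a spread decomposition.
\end{proposition}

\begin{proof}
No nonzero translation preserves a finite nonempty set, so $a_m=mt_m$. To split a
tree $\alpha$, we delete the smallest edge at its root. The component containing the
root is $\alpha'$. The other component, rooted at the other end of the edge, is
$\alpha''$. Both are in $\cA$ by (2). To list the objects with split
$(\beta,\gamma)$, we try the at most $\Delta$ edges of $\LL$ at the root of $\beta$.
For each of them we translate the root of $\gamma$ to the other end, if possible,
and test whether the result is a tree in $\cT$ with the required split. So this is a
decomposition.

By induction, each constituent of $\alpha$ consists of a vertex $v$, which is its
root, together with some of the children of $v$ in $\alpha$ and all descendants of
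these children. Constituents on disjoint intervals are vertex-disjoint.

Suppose that $\alpha\in\cA_m$ has the prescribed constituents $u_1,\dots,u_k$, on
disjoint intervals of lengths $m_1,\dots,m_k$. Let $v_1,\dots,v_k$ be their roots in
$\alpha$. Delete all other vertices of these constituents. The deleted set is closed
under taking descendants, and it contains neither the root of $\alpha$ nor any
$v_i$. What remains is therefore a rooted subtree $\kappa$, which belongs to
$\cA_{m_0}$ for $m_0=m+k-\sum_{i=1}^km_i$. Since the $u_i$ are prescribed, $\alpha$
is determined by $\kappa$ and the vertices $v_1,\dots,v_k$ of $\kappa$. Hence the
left-hand side of~\eqref{eq:spread} is at most $m^ka_{m_0}$.

We have $k\le m$, and $m_i\le m$ for $0\le i\le k$. Applying (3)
and~\eqref{eq:leaf}, each $k$ times, gives
\[
a_{m_0}a_{m_1}\cdots a_{m_k}
\le m^{k+1}(2m)^{ck}\,t_{m+k}
\le m^{k+1}(2m)^{ck}(2\Delta m)^k\,t_m .
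\]
As $mt_m=a_m$, this proves~\eqref{eq:spread} with $L(m)=2\Delta m^3(2m)^c$.
\end{proof}

\begin{remark}
The proof never puts a new branch in the place of an old one, which would usually
cause a collision. Condition (3) allows the pieces to be reassembled in any way at
all.
\end{remark}

\subsection{Animals}
Coding an animal by a spanning tree is a classical device~\cite{KR}. We need a code
that is inherited by subtrees, and the minimum spanning tree has this property.

\begin{theorem}[counting animals]\label{thm:animals}
The following classes, fixed or free, are spread-decomposable, and hence have
approximation schemes:
\begin{itemize}
\item site animals, bond animals, and lattice trees in any lattice;
\item hole-free polyominoes.
\end{itemize}
In particular, this holds for polyominoes, and for polycubes of any dimension.
\end{theorem}

\begin{proof}
We show that in each case the fixed structures are in size-preserving bijection with
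the fixed trees of an admissible family. The bijection and its inverse are
computable in polynomial time. Condition (1) is clear in all cases, a shortest path
of $\LL$ or a straight row of cells providing a member of a given size.

\smallskip
\emph{Lattice trees.}
Condition (2) is trivial. For (3), call the first coordinate of a vertex its
\emph{height}. Given trees $A$ and $A^*$ of sizes $i$ and $j$, translate them so that
a highest vertex of $A$ lies over $0\in\ZZ^d$, and a lowest vertex of $A^*$ lies over
$(1,0,\dots,0)$. They are now disjoint and at bounded distance from each other. Add
a shortest path of $\LL$ between them. The result is a tree with at most $i+j+c_0$
vertices, for a constant $c_0$. We can recover $A$ and $A^*$ from it if we mark the
added vertices and one highest vertex of $A$. Hence
\[
t_it_j\le(i+j)^{O(1)}\sum_{l=0}^{c_0}t_{i+j+l},
\]
and (3) follows from~\eqref{eq:leaf}.

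\smallskip
\emph{Site animals.}
We code an animal by the minimum spanning tree of the subgraph that it induces, with
respect to our order on the edges. A lattice tree $T$ is such a code if and only if
every other edge of $\LL$ between two vertices of $T$ is larger than all edges on the
path of $T$ between these vertices. This property passes to subtrees, which gives
(2). Condition (3) is proved as for trees, by adding the inner vertices of a shortest
path between the two animals.

\smallskip
\emph{Bond animals.}
These are the site animals of the line graph of $\LL$, which is again a lattice.

\smallskip
\emph{Hole-free polyominoes.}
We use the same code as for site animals, with all vertical edges ordered before all
horizontal ones. The code $T$ of a polyomino $A$ then contains every vertical edge
between two cells of $A$. Let $A$ be hole-free, and let $Q$ be the vertex set of a
subtree of $T$. Suppose that $\ZZ^2\setminus Q$ has a finite component $Z$. Every
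cell outside $A$ is joined to infinity by a path avoiding $A$, so $Z\subseteq A$. A
maximal vertical segment of $Z$ has a cell of $Q$ directly above it and another
directly below it. The vertical path between these two cells lies in $T$. It
therefore lies in the subtree, which is a contradiction. So $Q$ is hole-free, and (2)
holds.

For (3) we use the usual concatenation~\cite{Klarner}. Place the lexicographically
largest cell of $A$ at $(0,0)$, and the lexicographically smallest cell of $A^*$ at
$(1,0)$. Then $A$ lies in the half-plane $x\le0$ and $A^*$ lies in $x\ge1$. The cells
$(0,y)$ with $y>0$, and the cells $(1,y)$ with $y<0$, are empty. An empty cell with
$x\le0$ is joined to infinity by a path that avoids $A$. If this path leaves the
half-plane $x\le0$, it first does so from an empty cell $(0,y)$, and we can continue
instead along one of the two empty half-columns. The case $x\ge1$ is symmetric. So
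$A\cup A^*$ is hole-free. Its first $i$ cells in lexicographic order form $A$, and
hence $t_it_j\le t_{i+j}$.

\smallskip
By Proposition~\ref{prop:trees}, the rooted trees of each family have a spread
decomposition. They form a pointing of the fixed structures, with fibers of
cardinality $n$. They also form a pointing of the free structures. Indeed, a free
structure corresponds to a bounded number of fixed ones, and these can be listed by
applying coset representatives of the translation group.
\end{proof}

\begin{remark}
For polyominoes we can take $c=0$ and $\Delta=4$, so that $L(m)=8m^3$.
Self-avoiding paths satisfy (1) and (2), but we do not know (3) for them in low
dimensions. It is essentially the conjecture needed in~\cite{RS}.
\end{remark}

\subsection{Graphs}
The \emph{cut-rank} of a set $X$ of vertices in a graph $H$ is the rank, over
$\mathbb{F}_2$, of the submatrix of the adjacency matrix with rows $X$ and columns
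$V(H)\setminus X$. We call this submatrix the \emph{cut matrix} of $X$. Fix $r\ge1$.
An \emph{$r$-layout} of $X$ in $H$ is a rooted binary tree with leaf set $X$, such
that the set of leaves below any node has cut-rank at most $r$ in $H$. The graph $H$
has \emph{rank-width} at most $r$ if $V(H)$ has an $r$-layout~\cite{OS06}.

We use two published algorithms, both polynomial for fixed $r$.
\begin{itemize}
\item Vertex-colored graphs of rank-width at most $r$ can be put into canonical
form~\cite{GN}.
\item It can be decided whether an integer-valued symmetric submodular function that
vanishes on the empty set, given by an oracle, has branch-width at most
$r$~\cite{OS07}.
\end{itemize}
Apply the second algorithm to the cut-rank function, with $V(H)\setminus X$ treated
as a single element. This decides whether $X$ has an $r$-layout. A layout can then be
found by repeatedly merging two elements of $X$ for which the answer stays positive.

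A class of graphs is \emph{hereditary} if it is closed under induced subgraphs. It is
\emph{addable} if it is closed under disjoint unions, and under adding an edge
between two components.

\begin{theorem}[counting unlabeled graphs]\label{thm:graphs}
Let $\cG$ be a nonempty, hereditary, addable class of graphs of rank-width at most
$r$ that can be recognized in polynomial time. Then the unlabeled graphs in $\cG$,
and the connected ones among them, are spread-decomposable. Hence both classes have
approximation schemes.
\end{theorem}

\begin{proof}
Let $g_m$ be the number of unlabeled graphs in $\cG$ with $m$ vertices. Adding an
isolated vertex shows that $g_m\le g_{m+1}$. We claim that
\begin{equation}\label{eq:g}
g_ig_j\le(i+j+1)\,g_{i+j+1},\qquad g_{m+1}\le(m+1)^{O(1)}g_m .
\end{equation}
For the first inequality, take the disjoint union of two graphs, and add a marked
vertex with one neighbor in each component of the first graph. Both graphs can be
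recovered from the result.

For the second, we may assume that $m\ge2^r$. In an $r$-layout of a graph with $m+1$
vertices, take a lowest node with more than $2^r$ leaves below it. It has at most
$2^{r+1}$ leaves, and the rows of its cut matrix take at most $2^r$ values. So two of
these leaves, say $u$ and $v$, have neighborhoods that differ in at most $2^{r+1}$
vertices. The graph is determined by deleting $v$ and marking a bounded number of the
remaining vertices. This proves~\eqref{eq:g}.

\smallskip
\emph{The pointing.}
An object of $\cA_m$ is a pair $(H,R)$, up to isomorphism. Here $H\in\cG$, and $R$ is
a list of at most $r$ distinct vertices, the \emph{poles}. The set $X$ of the other
vertices must have $m$ elements and admit an $r$-layout in $H$. We have
\begin{equation}\label{eq:ag}
g_m\le a_m\le(m+r+1)^r g_{m+r}.
\end{equation}
By~\eqref{eq:g}, $\cA$ is a pointing of the unlabeled graphs in $\cG$, where
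$\varphi$ is defined on the objects without poles. The construction with a marked
vertex shows that there are at least $g_{m-1}/m$ connected graphs of size $m\ge2$. So
$\cA$ is also a pointing of the connected graphs.

\smallskip
\emph{The decomposition.}
To split an object, we compute an $r$-layout of $X$ from its canonical form, by a
fixed deterministic rule. Let $X'$ and $X''$ be the leaf sets of the two children of
the root. Choose, again by a fixed rule, a list $R'$ of vertices outside $X'$ whose
columns form a basis of the column space of the cut matrix of $X'$. Put
$\alpha'=(H[X'\cup R'],R')$, and define $\alpha''$ in the same way. These are
objects, because cut-ranks do not increase in induced subgraphs.

Suppose that $\alpha'$ and $\alpha''$ are given. Let $U'$ and $U''$ be the adjacency
matrices between their non-poles and their poles. The adjacency matrix between $X'$
and $X''$ has its columns in the column space of $U'$, and its rows in the column
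space of $U''$. So it equals $U'Q(U'')^{\mathsf T}$ for a matrix $Q$ with at most $r$
rows and columns. The adjacencies of a pole of $\alpha$ to $X'$ and to $X''$ also lie
in these two column spaces, and there are boundedly many graphs on the poles. This
leaves a bounded number of possibilities for $\alpha$. For each of them we test
whether it is an object with the given split, and we remove isomorphic duplicates.
Finally, edgeless graphs provide objects of every size. So we have a decomposition.

\smallskip
\emph{The spread condition.}
By induction, every proper constituent of $\alpha=(H,R)$ is isomorphic to a pair
$(H[Z\cup R_Z],R_Z)$ with $Z\subseteq X$, where the columns of $R_Z$ span the column
space of the cut matrix of $Z$ \emph{in $H$}. For the inductive step, note that
columns spanning the column space for $X'$ still do so after restriction to the rows
in a subset of $X'$. The statement also holds trivially for $\alpha$ itself.

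Let $\alpha\in\cA_m$ have the prescribed constituents $u_1,\dots,u_k$, on disjoint
intervals. They occupy disjoint sets $Z_1,\dots,Z_k$, of sizes $m_1,\dots,m_k$. In
$u_i$, fix a list $W_i$ of at most $r$ non-poles whose rows form a basis of the row
space of the matrix between non-poles and poles. Each row of that matrix is a linear
combination of the rows of $W_i$, with coefficients that depend only on $u_i$. By the
spanning property, the same relations hold in the whole cut matrix of $Z_i$ in $H$.

Delete the sets $Z_i\setminus W_i$ from $H$, and mark the lists $R,W_1,\dots,W_k$ in
the remaining graph $\kappa\in\cG$. This determines $\alpha$. The edges inside $Z_i$
are prescribed. The linear relations give first the edges between $Z_i$ and the
vertices of $\kappa$ outside $Z_i$, and then the edges between $Z_i$ and $Z_j$. Hence
the left-hand side of~\eqref{eq:spread} is at most
\[
(m+r+1)^{r(k+1)}\,g_{m-\sum m_i+r(k+1)} .
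\]
Multiply this by $a_{m_1}\cdots a_{m_k}$, and apply~\eqref{eq:ag} and the first
inequality of~\eqref{eq:g}. The product is at most $(m+1)^{O(k)}g_{m+r(2k+1)+k}$. By
the second inequality of~\eqref{eq:g}, this is at most
$(m+1)^{O(k)}g_m\le(m+1)^{O(k)}a_m$.
\end{proof}

\begin{remark}
The theorem applies to the class of all graphs of rank-width at most $r$. For $r=1$
these are the distance-hereditary graphs, which have been enumerated by means of
their unique split decomposition~\cite{CFL}. The theorem also covers trees, cacti,
and outerplanar graphs, which are examples in~\cite{BFKV}.
\end{remark}

\subsection{Growth constants}
For an admissible family, put $\lambda=\limsup t_m^{1/m}$. For polyominoes this is
Klarner's constant. Passing from fixed to free structures does not change it.

\begin{theorem}[computing growth constants]\label{thm:growth}
For every admissible family, and in particular for each class in
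Theorem~\ref{thm:animals}, there is a randomized algorithm that computes $\lambda$ to
within $\eps$, with probability at least $1-\delta$, in time polynomial in $1/\eps$
and $\log(1/\delta)$.
\end{theorem}

\begin{proof}
For $n\ge2$ let $\lambda_n=\max\{t_m^{1/m}:n\le m\le\Delta n\}$. We show that
\begin{equation}\label{eq:lambda}
|\log\lambda_n-\log\lambda|=O\Bigl(\frac{\log n}{n}\Bigr).
\end{equation}
Iterating $t_{2m}\ge t_m^2/(2m)^c$ gives
\[
\log\lambda\ \ge\ \frac{\log t_m}{m}-\sum_{i\ge1}\frac{c\log(2^im)}{2^im},
\]
which is one half of~\eqref{eq:lambda}.

For the other half we cut a large tree into pieces, as in~\cite{JvR,Bui}. Root a tree
of the family with $s$ vertices. As long as at least $n$ vertices remain, remove a
vertex together with its remaining descendants, chosen so that the piece removed is
as small as possible subject to having at least $n$ vertices. Such a piece has at
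most $1+\Delta(n-1)\le\Delta n$ vertices. We obtain at most $s/n$ pieces, and
possibly a remainder of fewer than $n$ vertices. All of them are in the family.

List these rooted trees, up to translation, in breadth-first order. Each piece is
given by its size, its shape, and its root. So there are at most
$C_n\,s\,(\Delta n)^{2s/n}\lambda_n^s$ lists, where $C_n$ does not depend on $s$. The
tree is determined by the list and by the set of pairs (listed vertex, edge of $\LL$
at that vertex) from which a later piece hangs. This set has at most $s/n$ elements
out of at most $\Delta s$, so there are at most $(e\Delta n)^{s/n}$ choices for it.
Letting $s\to\infty$ gives $\lambda\le\lambda_n(e\Delta^3n^3)^{1/n}$. This
proves~\eqref{eq:lambda}, and also that $\lambda$ is finite.

Now take $n$ of order $\eps^{-2}$. By Theorem~\ref{thm:count} and
Proposition~\ref{prop:trees}, we can estimate all $t_m$ with $n\le m\le\Delta n$ to
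within a factor $2$. This determines $\lambda_n$ to within a factor $2^{1/n}$.
\end{proof}

\section{Application to Random Generation}\label{sec:gen}

Every object of size $n$ has the same probability of belonging to $S_{[n]}$. A random
member of $S_{[n]}$ is nevertheless slightly biased, because the cardinality of the
population is random. We remove this bias in two steps. Throughout this section we
use the notation of Section~\ref{sec:pop} with $\eps=1/4$, and we write $S=S_{[n]}$.

\subsection{Resampling a population}
Given rates $p_1,\dots,p_n$, we define a Markov chain on $\cA_n$ as in
Figure~\ref{fig:chain}. One step takes polynomial time.

\begin{figure}[ht]
\begin{tabular}{|l|}
\hline\\[-.25cm]
{\bf Input:} the current object $\alpha\in\cA_n$.\\[.1cm]
\hspace{.6cm}Compute the populations with fresh coins,\\
\hspace{1.2cm}except that all coins in $D(\alpha)$ are declared to succeed;\\
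\hspace{.6cm}Draw $j\in[M]$ uniformly at random;\\
\hspace{.6cm}{\bf if} there is no overflow and $j\le|S|$ {\bf then return} the $j$-th
element of $S$\\
\hspace{.6cm}{\bf else return} $\alpha$.\\[.1cm]
\hline
\end{tabular}
\caption{One step of the resampling chain.}\label{fig:chain}
\end{figure}

\begin{proposition}\label{prop:chain}
If $p_1,\dots,p_n$ are good, the transition matrix $\Pi$ of the chain is symmetric,
and
\[
\Pi(\alpha,\beta)\ge\frac1{128\,n^2a_n}\qquad\text{for all }\alpha,\beta\in\cA_n .
\]
Hence, from any initial object, the distribution after $K$ steps is within
$e^{-K/(128n^2)}$ of the uniform distribution in total variation.
\end{proposition}

\begin{proof}
Declaring the coins in $D(\alpha)$ to succeed is the same as conditioning on
$\alpha\in S$, an event of probability $p_n$. Therefore
\begin{equation}\label{eq:kernel}
\Pi(\alpha,\beta)\ge\frac1{Mp_n}\,\PP(\alpha,\beta\in S\text{ and no overflow}),
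\end{equation}
with equality if $\alpha\ne\beta$. So $\Pi$ is symmetric.

By Lemma~\ref{lem:overlap},
$\PP(\alpha,\beta\in S)=p_n^2\,w_{D(\alpha)}(\beta)\ge p_n^2$. Condition on this
event, that is, on the success of all coins in the closed set
$F=D(\alpha)\cup D(\beta)$. An object $\gamma$ of size $|I|$ then belongs to $S_I$
with probability $p_{|I|}w_F(I,\gamma)$. Since $|F|\le4n$, the lemma gives
\[
\EE\bigl(|S_I|\bigm|\alpha,\beta\in S\bigr)
\le p_{|I|}a_{|I|}\Bigl(1+\frac LN\Bigr)^{4n}\le12N .
\]
The conditional probability of an overflow is thus at most $12n^2N/M\le1/4$. Using
$p_n\ge N/a_n$ and $M\le96n^2N$ in~\eqref{eq:kernel}, we obtain
\[
\Pi(\alpha,\beta)\ge\frac{3p_n}{4M}\ge\frac1{128\,n^2a_n}.
\]
The uniform distribution is stationary, and each step draws from it with probability
at least $1/(128n^2)$. The last assertion follows.
\end{proof}

\subsection{Exact uniformity}
\begin{theorem}[exact sampling]\label{thm:sample}
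Every spread-decomposable class has an exact sampler.
\end{theorem}

\begin{proof}
First consider a class $\cA$ with a spread decomposition. For odd $K$, let
$\mathsf A_K$ be the following algorithm. It calibrates the rates with $K$ trials for
each size, runs $K$ steps of the chain from a fixed object of $\cA_n$, and returns
the result. Let $\nu_K$ be its output distribution. By~\eqref{eq:calib} and
Proposition~\ref{prop:chain},
\begin{equation}\label{eq:nu}
\bigl|\nu_K(\alpha)-1/a_n\bigr|\le ne^{-K/8}+e^{-K/(128n^2)}
\qquad(\alpha\in\cA_n).
\end{equation}

We claim that $\nu_K$ can be computed exactly in time $2^{q(n)}K^{O(1)}$, where the
polynomial $q$ does not depend on $K$. Each rate takes one of $O(B)$ values, so the
number of rate vectors is at most exponential in a polynomial of $n$. The set $\cA_n$
can be listed within such a bound, by using the decomposition. For any rates, good or
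not, one trial and one step of the chain use a number of fair bits that is bounded by
a polynomial in $n$. Running through all values of these bits gives the distribution
of a trial and the matrix $\Pi$. The distribution of a median of $K$ trials is then
given by binomial sums, and this yields the distribution of the rate vector. Finally
we compute $\Pi^K$ for every rate vector. All probabilities are dyadic rationals with
$Kn^{O(1)}$ bits, so the claim follows.

Enlarge $q$ so that the same time bound allows us to draw, in expectation, from any
rational distribution on $\cA_n$ whose entries have $Kn^{O(1)}$ bits. Put
$\eta=2^{-q(n)}$. By~\eqref{eq:nu}, we can choose $K$ polynomial in $n$ such that
\[
\nu_K(\alpha)\le\frac1{a_n}+\eta2^{-B}\le\frac{1+\eta}{a_n}
\qquad\text{for all }\alpha .
\]
Then
\[
\nu^*(\alpha)=\frac1\eta\Bigl(\frac1{a_n}-(1-\eta)\nu_K(\alpha)\Bigr)
\]
is nonnegative and sums to $1$. With probability $1-\eta$ we run $\mathsf A_K$. With
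probability $\eta$ we compute $\nu^*$ and draw from it. The output is exactly
uniform, and the expected running time is polynomial. Forgetting the word attached in
Section~\ref{sec:pop} preserves uniformity.

Now let $\cA$ be a pointing of $\cB$. We draw $\alpha\in\cA_n$ uniformly and return
$\varphi(\alpha)$ with probability $f(\alpha)$; otherwise we start again. In one
round, each element of $\cB_n$ is returned with probability $1/a_n$. The expected
number of rounds is $a_n/b_n\le P(n)$.
\end{proof}

\subsection{Examples}
Combining Theorem~\ref{thm:sample} with Theorems~\ref{thm:animals}
and~\ref{thm:graphs}, we obtain the samplers announced in the introduction.

\begin{theorem}[sampling animals and graphs]\label{thm:final}
In each of the following classes, a structure of size $n$ can be generated exactly
uniformly at random in expected time polynomial in $n$:
\begin{itemize}
\item fixed or free site animals, bond animals, and lattice trees in any lattice, in
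particular polyominoes and polycubes;
\item fixed or free self-avoiding polygons of the square lattice, by area;
\item unlabeled graphs, or connected unlabeled graphs, in any hereditary, addable
class of bounded rank-width that can be recognized in polynomial time.
\end{itemize}
\end{theorem}

These samplers need no oracle for the values of generating functions. They compute
their only numerical parameters, the rates, from their own populations.

\begin{thebibliography}{99}

\bibitem{AV} D. Aldous and U. Vazirani.
``Go with the winners'' algorithms.
\emph{Proc. 35th FOCS} (1994), 492--501.

\bibitem{ADH} C. Andrieu, A. Doucet, and R. Holenstein.
Particle Markov chain Monte Carlo methods.
\emph{J. R. Stat. Soc. Ser. B} 72 (2010), 269--342.

\bibitem{ALV} C. Andrieu, A. Lee, and M. Vihola.
Uniform ergodicity of the iterated conditional SMC and geometric ergodicity of
particle Gibbs samplers. \emph{Bernoulli} 24 (2018), 842--872.

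\bibitem{ACJR} M. Arenas, L. A. Croquevielle, R. Jayaram, and C. Riveros.
When is approximate counting for conjunctive queries tractable?
\emph{Proc. 53rd STOC} (2021).

\bibitem{BRS} G. Barequet, G. Rote, and M. Shalah.
$\lambda>4$: an improved lower bound on the growth constant of polyominoes.
\emph{Comm. ACM} 59(7) (2016), 88--95.

\bibitem{BS} G. Barequet and M. Shalah.
Improved upper bounds on the growth constants of polyominoes and polycubes.
\emph{Algorithmica} 84 (2022).

\bibitem{BCP} A. Blanca, S. Cannon, and W. Perkins.
Fast and perfect sampling of subgraphs and polymer systems.
\emph{ACM Trans. Algorithms} 20 (2024).

\bibitem{BFKV} M. Bodirsky, \'E. Fusy, M. Kang, and S. Vigerske.
Boltzmann samplers, P\'olya theory, and cycle pointing.
\emph{SIAM J. Comput.} 40 (2011), 721--769. arXiv:1003.4546.

\bibitem{Bui} V. Bui.
An asymptotic lower bound on the number of polyominoes.
\emph{Ann. Comb.} 28 (2024).

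\bibitem{CFL} C. Chauve, \'E. Fusy, and J. Lumbroso.
An exact enumeration of distance-hereditary graphs.
\emph{Proc. ANALCO} (2017).

\bibitem{DFLS} P. Duchon, P. Flajolet, G. Louchard, and G. Schaeffer.
Boltzmann samplers for the random generation of combinatorial structures.
\emph{Combin. Probab. Comput.} 13 (2004), 577--625.

\bibitem{FZV} P. Flajolet, P. Zimmermann, and B. Van Cutsem.
A calculus for the random generation of labelled combinatorial structures.
\emph{Theoret. Comput. Sci.} 132 (1994), 1--35.

\bibitem{GLMP} A. G\"obel, J. Liu, P. Manurangsi, and M. Pappik.
Perfect sampling from rapid mixing. arXiv:2410.00882.

\bibitem{GJKSM} V. Gore, M. Jerrum, S. Kannan, Z. Sweedyk, and S. Mahaney.
A quasi-polynomial-time algorithm for sampling words from a context-free language.
\emph{Inform. and Comput.} 134 (1997), 59--74.

\bibitem{GN} M. Grohe and D. Neuen.
Canonisation and definability for graphs of bounded rank width.
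\emph{ACM Trans. Comput. Log.} 24 (2023).

\bibitem{Harary} F. Harary.
Unsolved problems in the enumeration of graphs.
\emph{Publ. Math. Inst. Hungar. Acad. Sci.} 5 (1960), 63--95.

\bibitem{HP} F. Harary and E. M. Palmer.
\emph{Graphical Enumeration}. Academic Press, 1973.

\bibitem{HNG} H.-P. Hsu, W. Nadler, and P. Grassberger.
Simulations of lattice animals and trees.
\emph{J. Phys. A} 38 (2005), 775--806.

\bibitem{JvR} E. J. Janse van Rensburg.
On the number of trees in $\ZZ^d$.
\emph{J. Phys. A} 25 (1992), 3523--3528.

\bibitem{JM} E. J. Janse van Rensburg and N. Madras.
Metropolis Monte Carlo simulation of lattice animals.
\emph{J. Phys. A} 30 (1997), 8035--8066.

\bibitem{Jensen} I. Jensen.
Enumerations of lattice animals and trees.
\emph{J. Stat. Phys.} 102 (2001), 865--881.

\bibitem{Klarner} D. A. Klarner.
Cell growth problems. \emph{Canad. J. Math.} 19 (1967), 851--863.

\bibitem{KR} D. A. Klarner and R. L. Rivest.
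A procedure for improving the upper bound for the number of $n$-ominoes.
\emph{Canad. J. Math.} 25 (1973), 585--602.

\bibitem{DC} F. Lindsten, A. M. Johansen, C. A. Naesseth, B. Kirkpatrick,
T. B. Sch\"on, J. A. D. Aston, and A. Bouchard-C\^ot\'e.
Divide-and-conquer with sequential Monte Carlo.
\emph{J. Comput. Graph. Statist.} 26 (2017), 445--458.

\bibitem{MC} K. S. Meel and A. de Colnet.
\#CFG and \#DNNF admit FPRAS. arXiv:2406.18224.

\bibitem{NW} A. Nijenhuis and H. S. Wilf.
\emph{Combinatorial Algorithms}, second edition. Academic Press, 1978.

\bibitem{OS06} S. Oum and P. Seymour.
Approximating clique-width and branch-width.
\emph{J. Combin. Theory Ser. B} 96 (2006), 514--528.

\bibitem{OS07} S. Oum and P. Seymour.
Testing branch-width.
\emph{J. Combin. Theory Ser. B} 97 (2007), 385--393.

\bibitem{RS} D. Randall and A. Sinclair.
Self-testing algorithms for self-avoiding walks.
\emph{J. Math. Phys.} 41 (2000), 1570--1584.

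\end{thebibliography}

\end{document}
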